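\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Reliable Computation with Noisy Gates at Polyloglogarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every Boolean circuit of size $S$ with $n$ inputs can be
simulated reliably by
\[ S(\log\log S)^{O(1)}+O(n\log n) \]
gates, each of which fails independently with a small constant probability.
The classical construction of von Neumann (1956), Dobrushin and Ortyukov
(1977) and Pippenger (1985) uses $O(S\log S)$ gates. The term $n\log n$ is
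known to be necessary. Thus the logarithmic price of noise has to be paid for
the input bits, but not for the steps of the computation. Nothing is assumed
about the depth or the wiring of the circuit, and neither its inputs nor its
outputs are encoded.

The main ingredient is a method of moving individual bits between encoded
blocks in an arbitrary pattern, without repeating them $\log S$ times and
without a routing network. Each bit is sent directly, and its delivery is
verified by a locally checkable certificate with $(\log\log S)^{O(1)}$ bits
per delivery. Concealing one wrong delivery requires more than $\log S$
faults in its vicinity.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

We give a new way of making Boolean circuits reliable. It applies to every
circuit, and its cost per gate is polynomial in $\log\log S$, where $S$ is the
size of the circuit. Von Neumann's method~\cite{vN56} costs $\log S$ per gate.

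The basic quantitative question about noisy computation is how much the noise
adds to the cost. Much is known about the cost of getting hold of the input.
Dutta and Radhakrishnan~\cite{DR15} showed that a noisy computation which
spends too little on its input bits can be simulated by an algorithm that
never looks at some of them. In this way they recovered the $\Omega(n\log n)$
bounds of Evans and Pippenger~\cite{EP99} for noisy decision trees, and proved
that majority needs $\Omega(n\log\log n)$ transmissions in a random sensor
network. The known lower bound for circuits with noisy gates,
$\Omega(n\log n)$ for parity~\cite{PST91,RS91,GG94}, has a similar cause:
an input that is read too few times remains uncertain.

These lower bounds charge for the inputs, and say nothing about a computation
that is much longer than its input. The classical upper bound charges a
logarithm for every gate. Its reason is equally simple: a single wrong
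intermediate value may ruin the output, so each of the $S$ values should be
right with probability about $1-1/S$. We show that this reliability can be had
far more cheaply, and that the lower bound is the true one up to a power of
$\log\log S$. The model is the following.

\begin{definition}[Noisy circuit]
A circuit is an acyclic network of gates with unrestricted fan-out. Each gate
computes a Boolean function of at most two bits, and some gates are designated
as outputs. The size is the number of gates plus the number of inputs.
\begin{description}
\item[Noise:] In an $\epsilon$-noisy circuit the gates are faulty
independently, each with probability at most $\epsilon$. The output of a
faulty gate is chosen by an adversary who knows the input and the set of
faulty gates. All readers of a gate see the same bit. The inputs themselves
are not faulty.
\item[Error:] The circuit computes $f$ with error $\delta$ if, for every input
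$x$ and every adversary, each output bit differs from the corresponding bit of
$f(x)$ with probability at most $\delta$.
\end{description}
\end{definition}

Von Neumann's model, in which each gate is negated with probability exactly
$\epsilon$, is a special case. We prove the following theorem.

\begin{theorem}[Main theorem]
\label{thm:main}
There are absolute constants $\epsilon_0>0$ and $A$ such that the following
holds for every fixed $\epsilon\in(0,\epsilon_0]$. If a function of $n$ bits
has a circuit of size $S\ge4$, then it is computed with error $6\epsilon$ by
an $\epsilon$-noisy circuit of size
\[ O\bigl(S(\log\log S)^{A}+n\log n\bigr). \]
\end{theorem}

\paragraph{Remarks:}
\begin{itemize}
\item For $S\ge n\log n$, the redundancy (the ratio of the noisy size to $S$)
drops from $O(\log S)$ to $(\log\log S)^{O(1)}$.

\item A Boolean function with circuit complexity $S$ and sensitivity
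$\Omega(n)$ needs $\Omega(S+n\log n)$ noisy gates~\cite{RS91,GG94}. The theorem
therefore determines the noisy complexity of every such function up to a factor
$O((\log\log S)^A)$. If $S\le n\log n/(\log\log n)^A$, this complexity is
$\Theta(n\log n)$.

\item The error cannot be less than $\epsilon$, since an output gate may be
faulty. We have not tried to optimize $A$ or $\epsilon_0$.
\end{itemize}

\subsection{Related work}

The bound $O(S\log S)$ is due to von Neumann~\cite{vN56}. It was proved
rigorously by Dobrushin and Ortyukov~\cite{DO77b}, and made explicit by
Pippenger~\cite{P85}. Pippenger also showed that constant redundancy suffices
for almost all functions, whose circuits have exponential size. We know of no
published bound for general circuits with redundancy $o(\log S)$, even when $S$
is much larger than $n$. The lower bound $\Omega(s\log s)$ for functions of
sensitivity $s$ was stated in~\cite{DO77a}. Correct proofs were given by
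Pippenger, Stamoulis and Tsitsiklis~\cite{PST91} for parity, and by Reischuk
and Schmeltz~\cite{RS91} and G\'acs and G\'al~\cite{GG94} in general.

The closest earlier construction is that of Spielman~\cite{Sp96}. He computes
on data encoded by bivariate polynomials, and makes the failure probability of
a parallel computation very small. His overhead is polylogarithmic in the
number of processors, so it does not improve on von Neumann's at constant
error. Romashchenko~\cite{Ro06} used locally decodable codes for reliable
computation. Anshu, Breuckmann, Golowich, Nguyen and Vazirani~\cite{ABGNV26}
recently used higher tensor powers to tolerate an almost linear number of
adversarial faults per step. These tensor constructions handle general wiring
by routing on a hypercube, which costs at least a logarithmic factor. Krishna
and Z\'emor~\cite{KZ25} showed that a code of constant rate and growing
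distance cannot support constant-depth operations on individual encoded bits.

In the noisy broadcast model, Gallager~\cite{Ga88} reduced the overhead of
repetition from $\log n$ to $\log\log n$, and Goyal, Kindler and
Saks~\cite{GKS08} proved this optimal for learning the whole input. We follow
Gallager in using a little repetition first and coding on small groups
afterwards. His protocol relies on the fact that every transmission is heard by
everyone, whereas in a circuit each reading of a bit costs a gate.

\subsection{Techniques}

We first describe the construction informally. Throughout the paper, $S$ is
sufficiently large, logarithms are to base two, and
\[ k=\lceil3\log S\rceil,\qquad \lambda=\lceil\log k\rceil. \]

\begin{definition}[Moderate quantities]
We write $\tO(m)$ for $m\lambda^{O(1)}$. A quantity is {\em moderate} if it is
at most $2^{\lambda^{O(1)}}$. The constants in the exponents are absolute.
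\end{definition}

At a cost of $\tO(1)$ per gate, repetition makes the fault probability smaller
than the inverse of any given moderate quantity. A set of moderately many gates
then contains at most $k$ faults, except with probability $S^{-3}$. In
Section~\ref{sec:modules} we show that a circuit of moderate size can be
evaluated on encoded data, with overhead $\tO(1)$, in the presence of $k$
faults. This uses Spielman's encoding, together with the idea of checking a
step and repeating it if necessary, which is familiar from interactive
coding~\cite{Sc92}. So we cut the given circuit into pieces of moderate size.

The real difficulty lies in the wires between the pieces. Two pieces may be
joined by just one wire, and then there is nothing with which its bit can be
encoded. Repeating the bit costs a factor $\log S$. Gathering bits by a routing
network costs nearly as much.

Section~\ref{sec:routing} solves this problem. We add auxiliary links between
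the pieces so that a typical link lies on $h=O(\lambda)$ closed walks, called
rings, each with $h$ links. Each link holds one symbol for each of its rings.
In every round it gives up one symbol, which is added to the symbols of all the
other links of that ring, and it uses the vacated place for a parity symbol.
The amount of data on a link is unchanged by a round. A disagreement between
the two ends of a link, however, is forced to spread to other links, or else a
local test fails. With slightly more redundancy, the number of disagreeing
links doubles every $h$ rounds. After $O(\lambda)$ doublings it is larger than
$k$ faults can account for. Hence every wrong delivery causes an alarm nearby.
Alarms are rare, and we can afford to resend the bits near them along many
disjoint detours.

The rings form a code on a graph of large girth in the sense of
Tanner~\cite{Ta81}. Sending a message around short cycles to avoid faulty edges
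is the idea behind the cycle covers of Parter and Yogev~\cite{PY19}, and our
detours use the system of lines of Wenger~\cite{We91}. The certificate of
Section~\ref{sec:certificate} is the main new ingredient.

\section{Circuits of moderate size}
\label{sec:modules}

Let $q$ be the least power of two with $q\ge k^4$, and put
\[ w=q^2,\qquad \kappa=kw. \]
Let $\F$ be the field with $4q$ elements, and fix $H\subseteq\F$ with $|H|=q$.

\begin{definition}[Word, representation]
A {\em word} is a string of $w$ bits, viewed as a function
$x:H\times H\to\{0,1\}\subseteq\F$. Its {\em extension} is the polynomial of
degree less than $q$ in each of two variables that agrees with $x$ on
$H\times H$. A table $\F\times\F\to\F$ {\em represents} $x$ if it agrees with
the extension outside at most $k$ rows.
\end{definition}

A table represents at most one word, and is stored on $\tO(w)$ wires. We need
three facts.

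\begin{enumerate}
\item The fault probability can be reduced at polylogarithmic cost.

\begin{lemma}
\label{lm:reduce}
Let $\epsilon\le1/400$ and let $r$ be odd.
\begin{enumerate}
\item[(a)] A formula of depth $d$ can be replaced by an $\epsilon$-noisy
circuit of size $2^{O(d)}$ that is correct on all inputs, outside an event of
probability at most $5\epsilon$ that depends only on its set of faulty gates.
\item[(b)] If each bit is carried as the majority of $r$ wires, then each gate
can be simulated by $r^{O(1)}$ $\epsilon$-noisy gates, in such a way that the
simulated circuit is $2^{-r}$-noisy.
\end{enumerate}
\end{lemma}

\item Operations on whole words can be protected against $k$ faults. Part~(a)
is essentially from~\cite{Sp96}.

\begin{lemma}
\label{lm:words}
There are circuits of size $\tO(w)$ for the following tasks.
\begin{enumerate}
\item[(a)] {\em Word operations:} a constant word, bitwise XOR, bitwise AND, and
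any fixed permutation of the $w$ positions. With at most $k$ faults, the
circuit maps representations of the arguments to a representation of the result.
\item[(b)] {\em Unpacking:} with no fault, the circuit maps a representation of
$x$ to the $w$ bits of $x$.
\item[(c)] {\em Packing:} the circuit reads $w$ bits $x$. With at most $k$
faults its output represents some word, and with no fault it represents $x$.
\end{enumerate}
\end{lemma}

\item The same protection is available for any computation of moderate size,
however deep.

\begin{lemma}
\label{lm:module}
Suppose a function from tuples of words to tuples of words has a Boolean
circuit of moderate size $m$. Then there is a circuit of size $\tO(m+\kappa)$
which, whenever it has at most $k$ faults, maps representations of the
arguments to representations of the results.
\end{lemma}
\end{enumerate}

We call the circuits of Lemma~\ref{lm:module} {\em modules}. Modules can pass
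whole words to each other safely. Single bits have to go through unpacking and
packing, which are not safe.

\begin{definition}[Leads, scattered faults]
\label{def:scattered}
A {\em lead} is a connection that carries one bit out of a module, into a
module, or both. The leads of a module are unpacked and packed $w$ at a time,
and the circuits that do this are counted as part of the module. A lead is
{\em damaged} if an unpacking or packing circuit that it uses contains a fault.

During the construction we declare certain sets of gates, each of moderate
size, to be {\em watched}. Every module is watched. To watch a set of leads is
to watch the union of their unpacking and packing circuits. The faults are
{\em scattered} if every watched set contains at most $k$ of them.
\end{definition}

Suppose the faults are scattered. Then each module receives a definite bit on
each incoming lead, and computes correctly on what it receives. An undamaged
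lead delivers the right bit. A watched set of leads contains at most $\kappa$
damaged leads, since one fault damages at most $w$.

We now prove the three lemmas.

\begin{proof}[Proof of Lemma~\ref{lm:reduce}]
Part (a) is von Neumann's argument. Recursively, replace each subformula by
three independent copies followed by a majority circuit of four gates. Call the
result sound if these four gates are not faulty and at least two of the copies
have a non-faulty top gate and sound arguments. By induction, the probability
that it is unsound is at most $4\epsilon+3(11\epsilon)^2\le5\epsilon$.

For (b), replace a gate $g$ by $r$ independent circuits from (a), each of which
applies $g$ to the majorities of the incoming bundles. Majority has formulas of
depth $O(\log r)$, so the size is $r^{O(1)}$. Declare the simulated gate faulty
if most of the $r$ circuits are unsound. This has probability at most
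$2^r(5\epsilon)^{r/2}\le2^{-r}$, independently for different gates. An input,
or any other single wire, serves as a bundle when it is used $r$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:words}]
Univariate polynomials of degree less than $2q$ can be interpolated, evaluated
on $\F$, and recovered from their values on $\F$ with at most $k$ errors, by
circuits of size $\tO(q)$~\cite{Ju76,Sa77,Sp96}. (As $q\ge k^4$, fast
interpolation and evaluation together with the textbook syndrome decoder
suffice.) In this proof we also use representations of $\F$-valued arrays on
$H\times H$, defined in the same way.

(a) Let $\circ$ be addition or multiplication, and let $\sigma,\sigma'$ be
permutations of $H$. We compute the array
$(i,j)\mapsto(x\circ y)(\sigma i,\sigma'j)$ in two passes. In the first pass
there is a separate circuit for each column. It corrects that column of both
arguments, combines them by $\circ$, restricts the result to $H$, applies
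$\sigma$, and extends to a polynomial of degree less than $q$. Outside at most
$k$ columns, the resulting table agrees with a polynomial of degree less than
$q$ along columns and less than $2q$ along rows. In the second pass there is a
separate circuit for each row. It corrects the row, restricts it to $H$,
applies $\sigma'$, and extends to degree less than $q$. Every row whose circuit
has no fault is now right.

This gives XOR and AND. A constant is a table of constant gates, where each
fault spoils at most one row. Identify $H$ with $\{0,1\}^{\log q}$. Then
$\sigma$ or $\sigma'$ can flip any one bit of the address of a position. By
Bene\v{s}'s theorem~\cite{Be64}, every permutation is a product of $O(\log w)$
layers, each exchanging some pairs of positions that differ in one specified
address bit. A layer has the form
$x\mapsto x\oplus(\mu\wedge(x\oplus\mathrm{flip}(x)))$ for a constant word $\mu$.

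(b) Correct the columns and read off the entries in $H\times H$.

(c) Compute the table of the extension without any protection. For each row and
each column, a separate checker raises a flag if that line is not a polynomial
of degree less than $q$. Then, for each row, a separate unit reads all $8q$
flags. It outputs the row if no flag is raised, and zeros otherwise.

If some flag is raised, the output represents zero. Otherwise every line with a
fault-free checker has degree less than $q$. Interpolate a bivariate polynomial
through $q$ such rows. It agrees with every column that has a fault-free
checker. There are at least $q$ of these columns, so it agrees with every row
that has a fault-free checker. Thus the output represents an $\F$-valued array.
Finally, raise this array to the power $4q-1$ by $O(\log q)$ multiplications.
This makes it a word, and leaves it unchanged if it was one already.
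\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:module}]
We use two classical simulations.
\begin{enumerate}
\item[(i)] A fixed multitape Turing machine evaluates any circuit of size $m$,
given its description and its input, in $m(\log m)^{O(1)}$ steps~\cite{P77}.
(It evaluates the two halves of a topological order recursively, and passes
values between them by sorting.)
\item[(ii)] $T$ steps of a multitape machine can be simulated by a circuit of
size $O(T\log T)$. The simulation is on-line: the response to the first $j$
input symbols is computed without reading later ones~\cite{PF79}.
\end{enumerate}
Cut the tapes of the machine in (i) into blocks of $w$ cells, so that a block
is $O(1)$ words. A {\em register} holds the state, the head positions, and, for
each tape, the scanned block and its two neighbors. The other blocks of each
tape are kept on two stacks. A {\em stage} performs $w$ steps inside the
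register, and then recenters it with at most one push or pop on each stack.
Once the machine has halted, a stage does nothing. The computation is complete
after $T_0=\tO(m/w+1)$ stages.

A stage is a function $g$ from $O(1)$ words (the register and the tops of the
stacks) to $O(1)$ words (the new register, the blocks to be pushed, and the
stack commands). We let each command bit be repeated to fill a word. By (ii),
$g$ has a circuit of size $\tO(w)$. We may assume that this circuit consists of
NAND gates, has fan-out at most two, and has a multiple of $w$ gates. A stack of
blocks is $w$ stacks of cells that receive the same commands. So, by (ii)
again, $T$ stack operations can be carried out by $O(T\log T)$ bitwise word
operations.

To attempt a stage, unpack the arguments of $g$, evaluate its circuit without
protection, and pack the values of all its gates into a list $u$ of $\tO(1)$
words. Everything that follows uses word operations only. From $u$ and the
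original argument words, form the lists $u'$ and $u''$ of the first and second
arguments of the gates. As each bit is used at most twice, this takes two
masked permutations for each pair of a source word and a destination word. The
list $u$ is correct exactly when $u\oplus(u'\wedge u'')$ consists of ones. Take
the AND of the words in this list, and then successively the AND with the
cyclic shifts by $1,2,4,\ldots,w/2$. The result is the word of all ones if $u$
is correct, and the zero word otherwise. Use it as a mask to select the outputs
of $g$ in the first case, and the old register and idle stack commands in the
second.

An attempt costs $\tO(w)$ gates. With at most $k$ faults in all, every word
operation is correct and every packing yields some word. Hence each attempt
either performs the next stage or changes nothing, and the latter happens only
if the attempt contains a fault. So $T_0+k$ attempts complete the computation.
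Loading the arguments and the constant description of the circuit, and popping
the results, take $\tO(m/w+1)$ further stack operations. The total size is
$\tO(m+kw)$.
\end{proof}

\section{Routing between modules}
\label{sec:routing}

The following theorem is the heart of the construction. It concerns a set $V$
of {\em nodes}, which may be arbitrarily large. Each node owns some modules. We
say that a node {\em holds} a string if the string is divided into words whose
representations are available to these modules.

\begin{theorem}
\label{thm:routing}
There is a moderate $K\ge\kappa^4$ with the following property. For every
finite set $V$ and all permutations $\pi_1,\ldots,\pi_K$ of $V$, there is a
circuit with $\tO(K|V|)$ gates and $\tO(K|V|)$ watched sets that does the
following whenever the faults are scattered. If each node $v$ initially holds
$K$ bits $(b_{i,v})_{i\le K}$, then each node $v$ finally holds
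$(b_{i,\pi_i^{-1}(v)})_{i\le K}$.
\end{theorem}

\paragraph{Preliminaries.}
We shall work with sets of {\em types}, where each type $\theta$ comes with a
permutation $\pi_\theta$ of $V$. A {\em link} is a pair $(\theta,v)$. It has two
{\em ends}: a {\em tail} located at $v$ and a {\em head} located at
$\pi_\theta(v)$. The two ends are regarded as distinct even if they are at the
same node. Each node has one tail and one head of every type. The proof has
three steps.
\begin{description}
\item[Step 1:] Deliver messages reliably when only a few links have one.
\item[Step 2:] Construct a certificate under which a wrong delivery causes an
alarm nearby.
\item[Step 3:] Use Step 1 to spread the alarms and to resend the bits near them.
\end{description}

\subsection{Sparse messages}

\begin{lemma}
\label{lm:sparse}
Let $t\ge20\kappa$ be a moderate power of two, and let $K=t^4$ types be given.
There are a circuit with $\tO(K|V|)$ gates and watched sets, and for each link
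$e$ a set $N(e)$ of at most $2K$ links, with the following property. Suppose
each node holds a string that marks some of the links leaving it. If the faults
are scattered and every $N(e)$ contains at most $t/10$ marked links, then each
node finally holds the string that says which links entering it are marked.
\end{lemma}

\begin{proof}
Identify the types with the points of $\F_t^4$, where $\F_t$ is the field with
$t$ elements, ordered by binary representation. For $s\in\F_t$ let
$u_s=(1,s,s^2,s^3)$. Any four of these vectors are linearly independent.

Take a line in a direction $u_s$, and list its points $x_0,\ldots,x_{t-1}$ by
increasing first coordinate. A {\em tour} is a sequence of links
$e_0,\ldots,e_{t-1}$ of these types, in which the head of each link is at the
same node as the tail of the next. Every link lies on exactly one tour in each
of the $t$ directions.

A {\em channel} is a set of $O(\log t)$ leads from one node to another, and it
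carries one packet or nothing. Give each link a first and a second channel,
both from its head to its tail. Give each tour a channel from the tail of $e_0$
to the head of $e_{t-1}$. The {\em route} of $e_j$ in this tour consists of the
first channels of $e_{j-1},\ldots,e_0$, the channel of the tour, and the second
channels of $e_{t-1},\ldots,e_{j+1}$. It goes from the tail of $e_j$ to the head
of $e_j$. So each link has $t$ routes, of $t$ channels each, and no two of them
share a channel.

We claim that if $e'\ne e$, then at most two routes of $e$ share a channel with
routes of $e'$. Let $x$ and $x'$ be the types of $e$ and $e'$. Suppose the route
of $e$ in direction $u_s$ shares a channel with the route of $e'$ in direction
$u_{s'}$. If $s=s'$, the two tours coincide, and $x'-x$ is a nonzero multiple of
$u_s$. If $s\ne s'$, the channel belongs to a link of type
$x+au_s=x'+a'u_{s'}$ with $a\ne0$. In both cases $x'-x$ is a combination of at
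most two of the direction vectors, in which $u_s$ has a nonzero coefficient.
There is at most one way to write $x'-x$ as a combination of at most two of
them. This proves the claim.

{\em The circuit.} The channels are used in $2t+1$ steps: the first channels by
decreasing first coordinate of their type, then the channels of the tours, and
then the second channels by decreasing first coordinate. Every route occupies
consecutive steps. A marked link of type $x$ launches the packet $(x,s)$ on its
route in direction $u_s$, for every $s$. (If more than $t$ marked links would
launch at one node in one step, only the first $t$ do so.) A packet together
with the channel on which it arrives determines at most one route. If there is
none, the packet is discarded. Otherwise it is forwarded along this route, or
counted if the route ends there. When several packets compete for a channel, one
is sent and the others are dropped. The head of $e$ declares $e$ marked if it
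counts more than $t/2$ packets for $e$.

Between two steps a node handles $O(t^3)$ records of $O(\log t)$ bits, except
that it handles $O(t^4)$ records just before and just after the middle step. The
next channel of a packet is found by arithmetic in $\F_t$. Selecting the marks,
resolving competition and counting take $O(1)$ passes of a sorting
network~\cite{Ba68}. To put the results in their places, sort them together
with one placeholder for each channel or type, let each placeholder copy its
result from the adjacent record, and sort the placeholders back. We use one
module for each node and step. Since $t\ge\kappa$, Lemma~\ref{lm:module} gives
$\tO(t^4)$ gates per node in all.

{\em Correctness.} Let $N(e)$ consist of the links that leave the same node as
$e$ or have a route sharing a channel with a route of $e$. A channel lies on at
most $t^2$ routes, so $|N(e)|\le2K$. For each $e$, watch the set of all leads on
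the routes of the links in $N(e)$. At most $\kappa$ of these channels have a
damaged lead; we call them damaged.

Call a link active if it is marked or if a damaged channel delivers a packet
belonging to one of its routes. Only active links have packets. A damaged
channel activates at most one link, so $N(e)$ contains at most $t/10+\kappa$
active links. Call a route of $e$ disturbed if it contains a damaged channel or
shares a channel with a route of another active link. By the claim, the number
of disturbed routes is at most $\kappa+2(t/10+\kappa)<t/2$. The limit on
launches is never reached, and an undisturbed route delivers a packet exactly
when $e$ is marked. So the head of $e$ decides correctly.
\end{proof}

By using the inverse permutations, we can also send marks from heads to tails.

\subsection{The certificate}
\label{sec:certificate}

Put
\[ P=\lceil\log\kappa\rceil+1,\qquad h=2P+4,\qquad R=P(h^2+1). \]
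All three are $\lambda^{O(1)}$, and $2^P>\kappa$.

\paragraph{Rings.}
Let $\Gamma_0$ be the following bipartite graph. Its left vertices are $L_{j,a}$
for $0\le j\le R$ and $1\le a\le h$; we call $j$ the {\em generation}. Its right
vertices are $Z_0$, and $Z_{j,a}$ for $1\le j\le R$ and $1\le a\le h$. The vertex
$Z_0$ is adjacent to all $L_{0,a}$. The vertex $Z_{j,a}$ is adjacent to
$L_{j,a}$ and to the $L_{j-1,a'}$ with $a'\ne a$. All vertices have degree $h$,
except the left vertices of generation $R$, which have degree one. By K\H{o}nig's
theorem, we can color the edges with $1,\ldots,h$ so that the edges at each
vertex have different colors.

We need a cover of $\Gamma_0$ with large girth. Let $\Delta$ be the number of
edges of $\Gamma_0$. By the theorem of Erd\H{o}s and Sachs~\cite{ES63}, there is
a $\Delta$-regular bipartite graph of girth greater than $4R$, with
$I\le\Delta^{O(R)}$ vertices on each side. Note that $I$ is moderate. Split its
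edges into perfect matchings, one for each edge of $\Gamma_0$. Replace each
vertex of $\Gamma_0$ by a copy of the corresponding side, and each edge by its
matching. Call the result $\Gamma_1$. Its vertices and edges inherit generations
and colors. A cycle in $\Gamma_1$ gives a closed walk without backtracking in the
Erd\H{o}s--Sachs graph, so $\Gamma_1$ has girth greater than $4R$.

Let $K\ge I$; its value will be fixed in Step 3. Let $\Gamma$ consist of
$\lceil K/I\rceil$ disjoint copies of $\Gamma_1$. The left vertices of $\Gamma$
will be our types, and there are $\tO(K)$ of them. We assign permutations to the
types by increasing generation. At the same time, we define a {\em ring} of $h$
links for each right vertex of $\Gamma$ and each node $v$.
\begin{itemize}
\item There are at least $K$ vertices above $Z_0$. All $h$ neighbors of the
$i$-th one receive the permutation $\pi_i$, or the identity if $i>K$. The ring
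consists of the $h$ parallel links of these types that leave $v$. For $i\le K$,
we choose one of the $h$ types, and call its link from $v$ the {\em data link}
for $b_{i,v}$.
\item A vertex above $Z_{j,a}$ has neighbors $\theta_1,\ldots,\theta_{h-1}$ of
generation $j-1$ and one neighbor $\theta$ of generation $j$. We put
$\pi_\theta=\pi_{\theta_{h-1}}\circ\cdots\circ\pi_{\theta_1}$. The ring consists
of the walk from $v$ along links of types $\theta_1,\ldots,\theta_{h-1}$,
together with the link $(\theta,v)$.
\end{itemize}
If directions are ignored, each ring is a closed walk; in the first case this
holds because $h$ is even. The walk pairs the $2h$ ends of the ring into $h$
{\em corners}, and the two ends of a corner are at the same node.

A link lies in exactly one ring for each neighbor of its type in $\Gamma$. Thus
the incidence graph of links and rings is a cover of $\Gamma$, and it inherits
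the coloring. Each ring has one link of each color. We write $Z(f,c)$ for the
ring in which the link $f$ has color $c$. It exists for all $c$ unless $f$ has
generation $R$.

\paragraph{Transcripts.}
Let $\EE$ be the smallest field of characteristic two with at least $Ih(R+1)$
elements. Label the types in each copy of $\Gamma_1$ by distinct elements of
$\EE$, and let $\alpha_f$ be the label of the type of the link $f$. Fix distinct
$\gamma_1,\ldots,\gamma_h\in\EE$. For $0\le p\le P$, let $\Sigma_p$ be the space
of polynomials over $\EE$ of degree at most $2p$. Call a vector
$a=(a[1],\ldots,a[h])\in\Sigma_p^h$ {\em balanced} if $\sum_c a[c]=0$, and let
\[ \cC_p=\Bigl\{a\in\Sigma_p^h:\ \sum_c a[c]=0,\ \ \sum_c\gamma_c\,a[c]=0\Bigr\}. \]
A nonzero balanced vector has at least two nonzero entries, and a nonzero vector
in $\cC_p$ has at least three. For $p<P$, fix an injective $\EE$-linear map
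\[ \Phi_p:\ \{\text{balanced vectors in }\Sigma_p^h\}\times\EE^h\ \longrightarrow\ \cC_{p+1}. \]
It exists, because the difference of the dimensions is
\[ (h-2)(2p+3)-(h-1)(2p+1)-h=h-5-2p>0. \]

A {\em transcript} for a link $f$ is a list of vectors
$a_f^{p,\tau}\in\Sigma_p^h$, one for each {\em phase} $0\le p\le P$ and each
{\em time} $0\le\tau\le h$. It has $\tO(1)$ bits. Its {\em fingerprints} are
\[ y_f^{p,\tau}=\sum_c\gamma_c\cdot a_f^{p,\tau}[c](\alpha_f)\ \in\EE. \]
The {\em ideal} transcripts are defined as follows. Fix a nonzero balanced
$z\in\Sigma_0^h$. Let $a_f^{0,0}=b_{i,v}\,z$ if $f$ is the data link for
$b_{i,v}$, and let $a_f^{0,0}=0$ for all other links. To pass from time $\tau-1$
to time $\tau$ in phase $p$, put $\xi_Z=a_g^{p,\tau-1}[\tau]$ for each ring $Z$,
where $g$ is the link of color $\tau$ in $Z$. Then put
\begin{equation}
\label{eq:round}
a_f^{p,\tau}[c]=a_f^{p,\tau-1}[c]+\xi_{Z(f,c)}\quad(c\ne\tau),
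\qquad
a_f^{p,\tau}[\tau]=\sum_{c\ne\tau}a_f^{p,\tau}[c],
\end{equation}
where a missing ring contributes zero. For $p<P$, the next phase starts with
\begin{equation}
\label{eq:phase}
a_f^{p+1,0}=\Phi_p\bigl(a_f^{p,h};\ y_f^{p,0},\ldots,y_f^{p,h-1}\bigr).
\end{equation}

\paragraph{Tests.}
Now suppose that each {\em end} of each link is given a transcript, possibly a
wrong one. For an end of a link that has color $c$ in a ring $Z$, define its
{\em increment} in $Z$ at time $\tau\ge1$ of phase $p$ to be
\[ a^{p,\tau-1}[c]+a^{p,\tau}[c]\quad\text{if }c\ne\tau,
\qquad\qquad a^{p,\tau-1}[c]\quad\text{if }c=\tau, \]
where $a$ is the transcript given to this end. The nodes make the following
tests.
\begin{enumerate}
\item[(T1)] At each end, all vectors are balanced and (\ref{eq:phase}) holds.
\item[(T2)] At each corner of each ring, the two ends have the same increments
in that ring.
\item[(T3)] At the tail of the data link for $b_{i,v}$, we have
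$a^{0,0}=b_{i,v}\,z$.
\end{enumerate}
Each test involves a single node. A failed test raises an {\em alarm} at the
ends involved. The ideal transcripts pass all the tests, since all their
increments in $Z$ are equal to $\xi_Z$. The head of a data link takes its
{\em tentative bit} to be $0$ if its vector $a^{0,0}$ is zero, and $1$ otherwise.

Fix a data link $e$, and consider the ball of radius $2R$ around it in the
incidence graph. Since $\Gamma$ has girth greater than $4R$, this ball is a tree,
and its links have distinct types. They therefore have distinct labels
$\alpha_f$. Root the tree at $e$, and let the {\em depth} of a link be half its
distance from $e$. The generation of a link is at most its depth. So a link of
depth less than $R$ lies in $h$ rings. At most one of them is its parent, and
the others are its {\em child rings}. The other links of its child rings are its
{\em children}.

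\begin{proposition}
\label{prop:sound}
Suppose the tentative bit of the data link $e$ is wrong, and there is no alarm at
any end of a link of depth at most $R$. Then at least $2^P$ links of depth at
most $R$ have different transcripts at their two ends.
\end{proposition}

\begin{proof}
Let $d_f^{p,\tau}$ be the sum of the vectors $a^{p,\tau}$ given to the two ends of
$f$. Call $f$ {\em dirty in phase $p$} if $d_f^{p,\tau}\ne0$ for some $\tau$. By
(T1) and linearity, the vectors $d_f^{p,\tau}$ are balanced and satisfy
(\ref{eq:phase}), with the fingerprints computed from $d_f$. We refer to
$d_f^{p,\tau}[c]$ as the entry of $f$ in the ring $Z(f,c)$.

Let $Z$ be a ring of the tree, and let $f_c$ be its link of color $c$. Add up the
increments of all $2h$ ends of $Z$. Grouped by corners, they cancel, by (T2).
Grouped by links, they give
\begin{equation}
\label{eq:conserve}
\sum_{c}d_{f_c}^{p,\tau-1}[c]=\sum_{c\ne\tau}d_{f_c}^{p,\tau}[c]
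\qquad(1\le\tau\le h).
\end{equation}

\medskip\noindent
{\bf Claim 1.} {\em If a link has a nonzero entry in $Z$ at time $0$ of phase
$p$, then another link of $Z$ is dirty in phase $p$.}

\smallskip
Let the link be $f_c$, and suppose no other link of $Z$ is dirty in phase $p$.
For $\tau<c$, equation (\ref{eq:conserve}) says that
$d_{f_c}^{p,\tau-1}[c]=d_{f_c}^{p,\tau}[c]$. For $\tau=c$, it says that
$d_{f_c}^{p,c-1}[c]=0$. Hence $d_{f_c}^{p,0}[c]=0$, a contradiction.

\medskip
We count a link among its own descendants, and call two links
{\em incomparable} if neither is a descendant of the other.

\medskip\noindent
{\bf Claim 2.} {\em Suppose $f$ has depth at most $R-(h^2+1)$ and is dirty in a
phase $p<P$. Then $f$ has two incomparable descendants, at most $h^2+1$ levels
below it, each of which is dirty in phase $p$ or in phase $p+1$.}

\smallskip
Suppose not. In the proof of this claim we consider only descendants of $f$, and
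we count levels from $f$.

Let $g$ be at level at most $h^2$. If $d_g^{p+1,0}\in\cC_{p+1}$ were nonzero, $g$
would have nonzero entries in at least three rings, and so in two child rings.
By Claim 1, each of these would contain a child of $g$ that is dirty in phase
$p+1$. These two children are incomparable. Hence $d_g^{p+1,0}=0$. Since $\Phi_p$
is injective, every $g$ at level at most $h^2$ satisfies
\begin{equation}
\label{eq:clean}
d_g^{p,h}=0,\qquad\quad
\sum_c\gamma_c\cdot d_g^{p,\tau}[c](\alpha_g)=0\quad(0\le\tau<h).
\end{equation}

Let $\tau$ be the largest time for which some link $g_0$ at level at most $h\tau$
has $d_{g_0}^{p,\tau}\ne0$. Such a time exists because $f$ is dirty, and $\tau<h$
by (\ref{eq:clean}). By maximality, $d_g^{p,\tau+1}=0$ for all $g$ at level at
most $h(\tau+1)$. So (\ref{eq:conserve}) shows that the entries at time $\tau$
sum to zero in every child ring of a link at level less than $h(\tau+1)$.

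From now on, all entries are taken at time $\tau$ of phase $p$. Let $g$ be at
level less than $h(\tau+1)$, with $d_g^{p,\tau}\ne0$. As this vector is balanced,
$g$ has a nonzero entry in some child ring. In every such ring, some child of $g$
also has a nonzero entry. But at most one child of $g$ is dirty in phase $p$.
Therefore there is exactly one such ring and exactly one such child, and the
entry of the child in this ring equals the entry of $g$.

Starting from $g_0$, we obtain in this way a descending path
$g_0,g_1,\ldots,g_h$. For $1\le i\le h-1$, the link $g_i$ has exactly two nonzero
entries, one in the ring it shares with $g_{i-1}$ and one in the ring it shares
with $g_{i+1}$. They are equal, since the vector is balanced. So all these
entries, along the whole path, are one and the same nonzero polynomial
$\psi\in\Sigma_p$. If $c\ne c'$ are the colors of the two entries of $g_i$, then
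(\ref{eq:clean}) gives
\[ (\gamma_c+\gamma_{c'})\,\psi(\alpha_{g_i})=0. \]
Thus $\psi$ has $h-1$ distinct roots, while its degree is at most $2p<h-1$. This
contradiction proves Claim 2.

\medskip
The tentative bit of $e$ is wrong and (T3) holds, so $e$ is dirty in phase $0$.
By Claim 2 and induction, for each $i\le P$ there are $2^i$ pairwise incomparable
links of depth at most $i(h^2+1)$, each dirty in some phase $p\le i$. The case
$i=P$ is the proposition.
\end{proof}

\subsection{Repair}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
Let $\cG$ be the graph on the ends in which we join the two ends of each link and
the two ends of each corner. Its degrees are at most $h+1$. The ends of a ring
form a cycle of length $2h$ in $\cG$, so any two of them are within distance $h$.
Put
\[ \rho=hR,\qquad B=2(h+1)^{2\rho+1}. \]
Call two links {\em near} if they have ends within distance $2\rho$ in $\cG$. At
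most $B$ links are near any given link. The numbers $B$ and $I$ are moderate and
do not depend on $K$. Let $t$ be the least power of two with
$t\ge\max\{20\kappa B,\,I\}$, and let $K=t^4$. The circuit works as follows.
\begin{enumerate}
\item Each bit $b_{i,v}$ leaves its node on a lead. Unprotected gates compute the
transcripts by (\ref{eq:round}) and (\ref{eq:phase}), with $\tO(1)$ gates for each
link. The transcript of each link is sent on leads, from the same gates, to both
of its ends.
\item Each node makes the tests and finds its tentative bits, using one module of
size $\tO(K)$. It {\em flags} the ends at which there is an alarm.
\item The flags are spread for $\rho$ rounds. In each round, every neighbor in
$\cG$ of a flagged end becomes flagged. Flags cross corners inside modules. They
cross links by Lemma~\ref{lm:sparse}, applied in both directions to $\tO(1)$
batches of $K$ types. (The last batch is filled with dummy types, which are never
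marked.)
\item Lemma~\ref{lm:sparse} is applied twice more, to the data links. We mark
first those with a flagged tail and bit $0$, and then those with a flagged tail
and bit $1$. A head that receives a mark outputs the corresponding bit. Any other
head outputs its tentative bit.
\end{enumerate}
The size is $\tO(K|V|)$. Each unprotected gate and each lead of part~1 belongs to
one link. Call a link {\em hit} if one of its gates is faulty or one of its leads
is damaged. Besides the sets watched so far, we watch the gates and leads of the
following sets of links:
\begin{itemize}
\item for each data link $e$, the links of depth at most $R$ from $e$;
\item for each set $N(e)$ in each application of Lemma~\ref{lm:sparse}, the links
near a member of $N(e)$.
\end{itemize}
These are $\tO(K|V|)$ sets of moderate size. Suppose the faults are scattered.
Then each of these sets contains at most $\kappa$ hit links.

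We first show that every application of Lemma~\ref{lm:sparse} succeeds. In
(\ref{eq:round}), a link uses values only from links that share a ring with it.
There are $(P+1)h$ such updates, and a test compares only links that share a
ring. The ideal transcripts raise no alarm. Hence every alarm is within distance
$h((P+1)h+1)\le\rho$ in $\cG$ of an end of a hit link. So, as long as the earlier
applications have succeeded, every flagged end is within distance $2\rho$ of an
end of a hit link, and every marked link is near a hit link. It follows that each
$N(e)$ contains at most $\kappa B\le t/10$ marked links, and the next application
succeeds as well.

Now consider a data link $e$. If its tail is flagged, part~4 delivers the right
bit. If not, there is no alarm within distance $\rho=hR$ of its tail, and so none
at any link of depth at most $R$ from $e$. If the tentative bit were wrong,
Proposition~\ref{prop:sound} would give $2^P>\kappa$ such links with different
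transcripts at their two ends. Both ends of a link read the same gates, so all
these links would be hit. This is impossible, and the tentative bit is right.
\end{proof}

\section{Proof of main Theorem}
\label{sec:main-theorem}

Let $K$ be as in Theorem~\ref{thm:routing}, and put $m=Kk$. We distinguish between
{\em physical} gates, which are $\epsilon$-noisy, and {\em simulated} gates, which
are provided by Lemma~\ref{lm:reduce}(b). All the circuits of the last two
sections will be built from simulated gates.

We still have to get the inputs into words. Here we use the classical
construction, in the following form~\cite{P85}. There is an absolute constant
$\epsilon_1>0$ such that, for $\epsilon\le\epsilon_1$, a circuit of size $s$ can be
simulated by $O(sk)$ physical gates, with a bundle of $O(k)$ wires for each of its
gates. Except with probability $s2^{-k}$, every bundle has the right majority.
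(The construction requires only that a small fraction of the gates be faulty in
each gadget, so the behavior of the faulty gates is irrelevant.) To avoid losing
factors of $\lambda$, we apply it only to a short hash of the input, which we
decode in the manner of Sipser and Spielman~\cite{SS96}.

\begin{proposition}
\label{prop:input}
Representations of the words formed by $m$ input bits can be computed with
$O(mk)$ physical gates, $\tO(m)$ simulated gates and $O(m)$ watched sets. Outside
an event of probability $O(m2^{-k})$, the result is right whenever the faults are
scattered.
\end{proposition}

\begin{proof}
Take $64$ groups of $\lceil\sqrt m\rceil$ checks, and join each input position to
one random check in each group. If a set of $j\le2\kappa$ positions has fewer than
$60j$ neighbors, then at least $4j$ of its $64j$ choices repeat an earlier one.
The probability that this happens for some set of size $j$ is at most
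\[ m^j\,2^{64j}\,(2\kappa/\sqrt m)^{4j}=(2^{68}\kappa^4/m)^j\le(2^{68}/k)^j. \]
As $k$ is large, we can fix a graph in which every set $X$ of at most $2\kappa$
positions has at least $60|X|$ neighbors. The hash consists of the parities of the
inputs at the nonempty checks, and has a circuit of size $O(m)$.

Compute the hash by the classical construction. For each hash bit, form a table in
which every row has its own circuit, which takes the majority of the bundle and
fills the row with it. This table is made of $\tO(w)$ simulated gates, and we watch
it. It then represents the word consisting of $w$ copies of the hash bit. A module
receives these $O(w\sqrt m)=O(m)$ bits as words. It also receives the $m$ inputs on
leads, with at most $\kappa$ errors.

The module repeatedly flips, in parallel, all positions with more than $32$ checks
that disagree with the hash. Let $X$ be the set of wrong positions before a round,
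with $0<|X|\le\kappa$. At least $56|X|$ checks have exactly one neighbor in $X$.
So at most $8|X|$ edges from $X$ go to other checks, and at most $|X|/4$ wrong
positions stay unflipped. If $Y$ is a set of at most $|X|$ right positions that are
flipped, then $60(|X|+|Y|)\le64|X|+32|Y|$, which gives $|Y|\le|X|/7$. Hence at
most $|X|/7$ right positions are flipped. Each round thus halves the number of
errors, and $O(\log\kappa)$ rounds remove them all. The module has size $\tO(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon_0=\min\{\epsilon_1,1/400\}$. If $S$ is bounded in terms of
$\epsilon$, the theorem follows from Lemma~\ref{lm:reduce}(a). So let $S$ be
large; in particular $mk\le S$. At a constant factor in size, we may assume that
the given circuit has fan-out at most two. List its inputs, padded by repetition
to a multiple of $m$, and then its gates in topological order. Cut this list into
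$O(S/m)$ {\em segments} of $m$ items, the last possibly shorter. Make the segments
the leaves of a balanced binary tree. Its depth is at most $k$.

Assign each wire between different segments to the lowest common ancestor $\nu$ of
these segments. The wire then runs from the left subtree of $\nu$ to the right
subtree. For each segment below $\nu$, divide its wires assigned to $\nu$ into
groups of $K$, the last possibly smaller. Let $V_\nu$ be the set of these groups.
Each segment has at most $k$ incomplete groups, so
\[ \sum_\nu|V_\nu|=O(S/K)+O(kS/m)=O(S/K). \]
The wires assigned to $\nu$ form a directed multigraph on $V_\nu$ with in-degrees
and out-degrees at most $K$. Add dummy arcs, which carry zeros, until all these
degrees are $K$. By K\H{o}nig's theorem, the arcs then split into $K$ permutations
of $V_\nu$. We place the circuit of Theorem~\ref{thm:routing} for these
permutations at $\nu$. The groups in the right subtree start with constant zero
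words.

Each segment becomes a module. It takes the words delivered to its incoming groups,
evaluates its gates, and writes the words of its outgoing groups in the required
order. This function has a circuit of size $O(m+kK)=O(m)$. A segment of inputs gets
its words from Proposition~\ref{prop:input}. The outputs of the given circuit leave
their modules on leads. The routing circuit at $\nu$ reads only from the left
subtree of $\nu$ and is read only by the right subtree, so the whole circuit is
acyclic. It has $\tO(S)$ simulated gates and $\tO(S)$ watched sets. Suppose the
faults are scattered and none of the exceptional events of
Proposition~\ref{prop:input} occurs. Then, by induction along the segments, every
segment module computes the right words.

Let $M$ be a moderate bound on the number of simulated gates in a watched set.
Nothing so far depends on the parameter $r$ of Lemma~\ref{lm:reduce}. We now take
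the least odd $r$ with $2^r\ge kM$, so that $r=\lambda^{O(1)}$. A watched set has
more than $k$ faults with probability at most $(M2^{-r})^k\le2^{-k}\le S^{-3}$.
Hence all segment modules are right except with probability $\tO(S^{-2})$. The lead
of a given output is damaged with probability at most $M2^{-r}\le1/k$. It ends in a
bundle of $r$ wires, whose majority we compute by Lemma~\ref{lm:reduce}(a), with
$r^{O(1)}$ physical gates. So each output is wrong with probability at most
\[ 5\epsilon+1/k+\tO(S^{-2})\le6\epsilon. \]

The number of physical gates is $\tO(S)\,r^{O(1)}+O((n+m)k)$. The first term is
$S(\log\log S)^{O(1)}$. The second is $O(n\log n+S)$, because
$n\log S=n\log n+n\log(S/n)\le n\log n+S$.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

We have shown that noisy gates can simulate any circuit at a cost of $O(\log n)$
per input and $(\log\log S)^{O(1)}$ per gate. Up to the second factor, the
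uncertainty about the inputs that drives the known lower bounds accounts for the
whole worst-case cost of noise in circuits. The step that makes this possible is
Theorem~\ref{thm:routing}, which permutes any number of encoded bits at a cost per
bit that does not depend on how many there are.

We do not know whether $O(S+n\log n)$ noisy gates always suffice. Our construction
loses powers of $\log\log S$ in the initial repetition, in the modules and in the
certificate, and all three losses would have to be removed. It also makes no
attempt to preserve depth. It would be interesting to know whether the same size
can be achieved with a small increase in depth.

\begin{thebibliography}{99}

\bibitem{ABGNV26} A.~Anshu, N.~P. Breuckmann, L.~Golowich, Q.~T. Nguyen and
U.~Vazirani. Classical adversarial fault-tolerance and PCPs. arXiv:2608.16860, 2026.

\bibitem{Ba68} K.~E. Batcher. Sorting networks and their applications.
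{\em AFIPS Spring Joint Computer Conference}, 1968.

\bibitem{Be64} V.~E. Bene\v{s}. Optimal rearrangeable multistage connecting
networks. {\em Bell System Tech. J.} 43, 1964.

\bibitem{DO77a} R.~L. Dobrushin and S.~I. Ortyukov. Lower bound for the redundancy
of self-correcting arrangements of unreliable functional elements.
{\em Problems Inform. Transmission} 13, 1977.

\bibitem{DO77b} R.~L. Dobrushin and S.~I. Ortyukov. Upper bound on the redundancy
of self-correcting arrangements of unreliable functional elements.
{\em Problems Inform. Transmission} 13, 1977.

\bibitem{DR15} C.~Dutta and J.~Radhakrishnan. A sampling technique of proving lower
bounds for noisy computations. arXiv, March 2015. Preliminary version in
{\em FOCS}, 2008.

\bibitem{ES63} P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite
mit minimaler Knotenzahl. {\em Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg
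Math.-Natur. Reihe} 12, 1963.

\bibitem{EP99} W.~Evans and N.~Pippenger. Average-case lower bounds for noisy
Boolean decision trees. {\em SIAM J. Comput.} 28, 1999.

\bibitem{GG94} P.~G\'acs and A.~G\'al. Lower bounds for the complexity of reliable
Boolean circuits with noisy gates. {\em IEEE Trans. Inform. Theory} 40, 1994.

\bibitem{Ga88} R.~G. Gallager. Finding parity in a simple broadcast network.
{\em IEEE Trans. Inform. Theory} 34, 1988.

\bibitem{GKS08} N.~Goyal, G.~Kindler and M.~Saks. Lower bounds for the noisy
broadcast problem. {\em SIAM J. Comput.} 37, 2008.

\bibitem{Ju76} J.~Justesen. On the complexity of decoding Reed--Solomon codes.
{\em IEEE Trans. Inform. Theory} 22, 1976.

\bibitem{KZ25} A.~Krishna and G.~Z\'emor. Tradeoffs on the volume of fault-tolerant
circuits. arXiv:2510.03057, 2025.

\bibitem{vN56} J.~von Neumann. Probabilistic logics and the synthesis of reliable
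organisms from unreliable components. In {\em Automata Studies}, Princeton
University Press, 1956.

\bibitem{PY19} M.~Parter and E.~Yogev. Low congestion cycle covers and their
applications. {\em SODA}, 2019. arXiv:1812.04492.

\bibitem{P77} N.~Pippenger. Fast simulation of combinational logic networks by
machines without random-access storage. {\em 15th Allerton Conference}, 1977.

\bibitem{P85} N.~Pippenger. On networks of noisy gates. {\em FOCS}, 1985.

\bibitem{PF79} N.~Pippenger and M.~J. Fischer. Relations among complexity measures.
{\em J. ACM} 26, 1979.

\bibitem{PST91} N.~Pippenger, G.~D. Stamoulis and J.~N. Tsitsiklis. On a lower bound
for the redundancy of reliable networks with noisy gates.
{\em IEEE Trans. Inform. Theory} 37, 1991.

\bibitem{RS91} R.~Reischuk and B.~Schmeltz. Reliable computation with noisy circuits
and decision trees: a general $n\log n$ lower bound. {\em FOCS}, 1991.

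\bibitem{Ro06} A.~Romashchenko. Reliable computations based on locally decodable
codes. {\em STACS}, 2006.

\bibitem{Sa77} D.~V. Sarwate. On the complexity of decoding Goppa codes.
{\em IEEE Trans. Inform. Theory} 23, 1977.

\bibitem{Sc92} L.~J. Schulman. Communication on noisy channels: a coding theorem for
computation. {\em FOCS}, 1992.

\bibitem{SS96} M.~Sipser and D.~A. Spielman. Expander codes.
{\em IEEE Trans. Inform. Theory} 42, 1996.

\bibitem{Sp96} D.~A. Spielman. Highly fault-tolerant parallel computation.
{\em FOCS}, 1996.

\bibitem{Ta81} R.~M. Tanner. A recursive approach to low complexity codes.
{\em IEEE Trans. Inform. Theory} 27, 1981.

\bibitem{We91} R.~Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s.
{\em J. Combin. Theory Ser. B} 52, 1991.

\end{thebibliography}

\end{document}
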